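\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\def\P{{\bf P}}
\def\C{{\bf C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\Pic{\mathop{\rm Pic}\nolimits}
\def\Sym{\mathbf{S}}
\def\hT{\widehat T}

\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\sc Proof.}]\rm}%
{\hfill$\square$\bigskip\endtrivlist}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{rema}[theo]{Remark}
\newtheorem{remas}[theo]{Remarks}

\begin{document}

\title{AMPLE COTANGENT BUNDLES\\ IN SMALL DEGREES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Ampleness of the cotangent bundle is a strong form of hyperbolicity: it excludes entire curves and forces all subvarieties to be of general type. Abelian varieties are a natural source of examples. Let $L_1,\dots,L_c$ be very ample line bundles on an abelian variety $A$ of dimension $n$. Answering a question of Lazarsfeld, Debarre proved in \cite{deb} that the intersection of general divisors $H_i\in|L_i^{e_i}|$ has ample cotangent bundle when $c\ge n/2$ and the exponents are suitably large. His proof, corrected with the help of \cite{ben}, needs $e_2,\dots,e_c>n$ when $A$ is simple. For arbitrary $A$, it needs these exponents to be large and divisible enough, with no explicit bound; in dimension $4$, exponents at least $5$ suffice.

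Brotbek and Darondeau (\cite{bd}) and Xie (\cite{xie}) later extended the theorem to all smooth projective ambient varieties. The effective bounds of Xie and of Deng (\cite{deng}) grow faster than exponentially with $n$. Coskun and Riedl (\cite{cr}) obtained much smaller bounds in the projective space, for $c\ge 2(n-c)-2$. In small degrees, Debarre and Izadi (\cite{di}) treated the intersection of two general translates of the theta divisor in a general principally polarized abelian fourfold.

We show that on an abelian variety, large exponents are never needed. Our main result, proved in section~\ref{s2}, is that {\em in any abelian variety of dimension $n$, the intersection of $c\ge n/2$ general divisors $H_i\in|L_i^{e_i}|$ has ample cotangent bundle in each of the following cases:
\begin{itemize}
\item the $L_i$ are ample and all $e_i\ge3$;
\item the $L_i$ are very ample and all $e_i\ge2$;
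\item the $L_i$ are very ample, the $e_i\ge1$ are arbitrary, and $c>n/2$.
\end{itemize}}
\noindent The exponent $3$ in the first case is optimal. In the first two cases, $H_1$ may be any smooth ample hypersurface, and we also get the best possible partial ampleness for $c<n/2$. For very ample line bundles in odd dimension, the third case removes all conditions on the exponents. We do not settle the case of arbitrary very ample line bundles when $n=2c$ (see \S\ref{ss24}).

As in \cite{deb}, we bound the loci where a constant vector field is tangent to the intersection. Instead of proving that certain hyperplane sections are irreducible, we count, in section~\ref{s1}, the configurations of points that lie on a locus of excessive dimension. Counts of this kind, for pairs of points, occur in Bogomolov's construction presented in \cite{deb}.

All varieties are complex. We use Grothendieck's convention for projective bundles. A vector bundle $\cE$ is {\em $k$-ample} (\cite{som}) if a positive multiple of $\cO_{\P(\cE)}(1)$ is globally generated and defines a morphism whose fibers have dimension at most $k$. For $k=0$, this is ampleness.

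\section{Tangent lines and configurations of points}\label{s1}

Let $A$ be an abelian variety of dimension $n\ge2$. We view the elements of $T=T_{A,0}$ as constant vector fields, and write $\P^{n-1}=\P(\Omega_{A,0})$ for the space of lines in $T$. For $X\subset A$ smooth and $\partial\in T$ nonzero, we set
$$X_\partial=\{x\in X\mid \partial\in T_{X,x}\}.$$
These sets are the fibers of the map $\P(\Omega_X)\to\P^{n-1}$, whence the following criterion.

\begin{prop}[\cite{deb}, Proposition 1]\label{crit}
The vector bundle $\Omega_X$ is $k$-ample if and only if $\dim(X_\partial)\le k$ for all nonzero $\partial\in T$.
\end{prop}

If $X$ has codimension $c<n$, one must therefore have $k\ge\max(n-2c,0)$.

A smooth ample hypersurface $H$, with equation $s$, is irreducible, and $H_\partial$ is the zero locus of the section $\partial s$ of $\cO_H(H)$. Since the stabilizer of $H$ is finite, this section is nonzero and $\dim(H_\partial)=n-2$.

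We will often use the fact that $A$ has only countably many abelian subvarieties. The abelian subvariety {\em generated} by an irreducible subvariety $F$ is the smallest one that contains $F-F$.

\subsection{Tangent lines}

Let $L$ be a very ample line bundle on $A$ and set $V=H^0(A,L)^*$. In a local trivialization of $L$, evaluation of sections defines a holomorphic map $x\mapsto\hat x$ with values in $V$. Given a nonzero $\partial\in T$, the subspaces
$$\C\hat x\ \subset\ \ell_x=\langle\hat x,\partial\hat x\rangle\ \subset\ \hT_x=\C\hat x+\{\partial'\hat x\mid\partial'\in T\}$$
of $V$ do not depend on the trivialization. Their dimensions are $1$, $2$, and $n+1$. A section $s$ of $L$ annihilates $\ell_x$ if and only if $s(x)=\partial s(x)=0$.

We say that $([\partial],x_1,\dots,x_m)\in\P^{n-1}\times A^m$ is {\em $L$-free} if the sum $\ell_{x_1}+\dots+\ell_{x_m}$ is direct. This is an open condition. It passes to subtuples, and it always holds for $m=1$.

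The next lemma is classical (see \cite{eil} for related uses of the same positivity).

\begin{lemm}\label{tan}
For any vector subspace $\Lambda$ of $V$, the closed set
$$Y_\Lambda=\{x\in A\mid \hT_x\cap\Lambda\ne0\}$$
has dimension less than $\dim(\Lambda)$.
\end{lemm}

\begin{proof}
The space $\hT_x$ is dual to the fiber at $x$ of the bundle $J^1(L)$ of $1$-jets. This bundle is an extension of $L$ by $\Omega_A\otimes L\simeq L^{\oplus n}$, hence is ample, and it is generated by $H^0(A,L)$. The morphism $\P(J^1(L))\to\P(H^0(A,L))$ is therefore finite. The set $Y_\Lambda$ is the projection to $A$ of the inverse image of a linear space of dimension $\dim(\Lambda)-1$.
\end{proof}

\subsection{Configurations of points}\label{ss12}

Let $X_0$ be either $A$ or a smooth ample hypersurface in $A$, and let $c_0\in\{0,1\}$ be its codimension. Thus $\dim((X_0)_\partial)=n-2c_0$ for all nonzero $\partial$. Let $L_i$, for $c_0<i\le c$, be very ample line bundles, and fix an integer $k\ge\max(n-2c,0)$.

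Set $W=\prod_{i>c_0}H^0(A,L_i)$. For $s\in W$, let $Z(s,\partial)$ be the set of $x\in(X_0)_\partial$ such that $s_i(x)=\partial s_i(x)=0$ for all $i>c_0$. For $s$ general, the $s_i$ cut out transversally in $X_0$ a smooth subvariety $X$, and $Z(s,\partial)=X_\partial$. The set of $s$ for which some $Z(s,\partial)$ has dimension at least $p=k+1$ is closed in $W$. If it is a proper subset, $\Omega_X$ is $k$-ample for $s$ general.

{\em We assume in this subsection that this set is the whole of $W$.} Spreading out from the geometric generic point of $W$, we obtain
\begin{itemize}
\item an irreducible variety $S$ and a dominant morphism $S\to W$, $\sigma\mapsto s_\sigma$, with finite fibers;
\item a morphism $S\to\P^{n-1}$, $\sigma\mapsto[\partial_\sigma]$;
\item a closed subvariety $\cF\subset S\times A$, flat over $S$, whose fibers $F_\sigma$ are integral of dimension $p$ and contained in $Z(s_\sigma,\partial_\sigma)$.
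\end{itemize}
For $m\ge0$, the $m$-fold fiber product $\cF^m$ of $\cF$ over $S$ is irreducible of dimension $\dim(W)+mp$. Let $P_m\subset\P^{n-1}\times A^m$ be the closure of
$$\{([\partial_\sigma],x_1,\dots,x_m)\mid \sigma\in S,\ x_1,\dots,x_m\in F_\sigma\}.$$
It is irreducible and invariant under permutations of the points. Forgetting a point defines a surjection $P_m\to P_{m-1}$, whose general fibers have dimension
\begin{equation}\label{dm}
d_m=\dim(P_m)-\dim(P_{m-1})\le n-2c_0.
\end{equation}

\begin{lemm}\label{count}
{\rm (i)} If a general point of $P_m$ is $L_i$-free for all $i>c_0$, then
$$\dim(P_m)\ge m(p+2c-2c_0).$$
{\rm (ii)} For $(\sigma,x)$ general in $\cF$, the tangent space $T_{F_\sigma,x}$ is not contained in $\C\partial_\sigma$.
\end{lemm}

\begin{proof}
The natural map $\cF^m\to W\times P_m$ has finite fibers. Over a point of $P_m$ that is free for all the $L_i$, its image lies in a vector subspace of $W$ of codimension $2m(c-c_0)$. Hence
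$$\dim(W)+mp\le\dim(P_m)+\dim(W)-2m(c-c_0),$$
which proves (i).

For $m=1$, this gives $\dim(P_1)\ge p+2c-2c_0>n-2c_0$. By (\ref{dm}), $P_0$ is not a point. If (ii) fails, each $F_\sigma$ is a curve tangent to $\partial_\sigma$ at all its smooth points, hence a translate of an elliptic curve with tangent space $\C\partial_\sigma$. There are only countably many elliptic curves in $A$, so $P_0$ is a point, a contradiction.
\end{proof}

We will contradict (i) by bounding $\dim(P_m)$ from above for a suitable $m$.

\section{Complete intersections}\label{s2}

The statements of this section are trivial for $n=1$, and we keep the assumption $n\ge2$ in the proofs.

\subsection{The case of powers}

\begin{theo}\label{main}
Let $H_1$ be a smooth ample hypersurface in an abelian variety $A$ of dimension $n$. Let $L_2,\dots,L_c$ be line bundles on $A$, each of which is of one of the following two types:
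\begin{itemize}
\item[\rm (a)] a power $M^e$, with $M$ ample and $e\ge3$;
\item[\rm (b)] a tensor product of two very ample line bundles.
\end{itemize}
For general $H_2\in|L_2|,\dots,H_c\in|L_c|$, the cotangent bundle of $H_1\cap\dots\cap H_c$ is $\max(n-2c,0)$-ample.
\end{theo}

This contains the first two cases announced in the introduction, since $H_1$ may be taken general in any very ample linear system.

\begin{proof}
The case $c=1$ was seen after Proposition~\ref{crit}, so let $c\ge2$. The $L_i$ are very ample (by Lefschetz's theorem for type (a)). Assume that the theorem fails, and apply \S\ref{ss12} with $X_0=H_1$ and $k=\max(n-2c,0)$. Since $p+2c-2\ge n-1$, Lemma~\ref{count} gives
\begin{equation}\label{low}
\dim(P_m)\ge m(n-1)
\end{equation}
whenever a general point of $P_m$ is free for $L_2,\dots,L_c$. Moreover, $P_1$ is contained in the irreducible variety $\P(\Omega_{H_1})$, so that
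\begin{equation}\label{up}
\dim(P_1)\le 2n-3\qquad\hbox{and}\qquad d_l\le n-2\quad\hbox{for all }l\ge1.
\end{equation}

For each of the two types that occurs, we will find an integer $m$ such that $\dim(P_m)<m(n-1)$ and a general point of $P_m$ is free for all the $L_i$ of that type. The smallest of these integers then contradicts (\ref{low}).

\medskip\noindent{\em Type} (b). Write each $L_i$ of this type as a product of two very ample line bundles, which we call the factors. Let $m$ be the least positive integer such that, for one of the factors, the sum
\begin{equation}\label{sum}
\C\hat x_1+\dots+\C\hat x_{m-1}+\hT_{x_m}
\end{equation}
is direct at no point of $P_m$. We have $m\ge2$.

For this factor, and at a general point of $P_{m-1}$, the vectors $\hat x_1,\dots,\hat x_{m-1}$ are independent by minimality of $m$. If $\Lambda$ is their span, the fiber of $P_m\to P_{m-1}$ is contained in $Y_\Lambda$. Lemma~\ref{tan} gives $d_m\le m-2$, hence, by (\ref{up}),
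$$\dim(P_m)\le 2n-3+(m-2)(n-2)+m-2=m(n-1)-1.$$

We now show that for every factor and every $l\in\{2,\dots,m\}$, the sum
\begin{equation}\label{sum2}
\C\hat x_1+\dots+\C\hat x_{l-1}+\ell_{x_l}
\end{equation}
is direct at a general point of $P_l$. If not, it is direct at no point of $P_l$. Take $\sigma$ general and $x_1,\dots,x_{l-2},x$ general in $F_\sigma$. Since $l-1<m$, the span $\Lambda$ of $\hat x_1,\dots,\hat x_{l-2}$ has dimension $l-2$ and meets $\hT_x$ trivially. Our assumption, applied to the tuple $(x_1,\dots,x_{l-2},y,x)$, gives $\hat y\in\Lambda\oplus\ell_x$ for all $y\in F_\sigma$. Differentiating at $y=x$, we get
$$\partial'\hat x\in(\Lambda\oplus\ell_x)\cap\hT_x=\ell_x\qquad\hbox{for all }\partial'\in T_{F_\sigma,x}.$$
Thus $T_{F_\sigma,x}\subset\C\partial_\sigma$, which contradicts Lemma~\ref{count}(ii).

Let $L_i=M\otimes M'$ be of type (b), and take a general point of $P_l$, with $2\le l\le m$. Since (\ref{sum2}) is direct for $M$, the sections $t$ of $M$ that vanish at $x_1,\dots,x_{l-1}$ take arbitrary values $(t(x_l),\partial t(x_l))$. Since it is direct for $M'$, some section $t'$ of $M'$ vanishes at $x_1,\dots,x_{l-1}$ and not at $x_l$. The sections $tt'$ of $L_i$ annihilate $\ell_{x_1},\dots,\ell_{x_{l-1}}$ and induce all linear forms on $\ell_{x_l}$. By induction on $l$, a general point of $P_m$ is $L_i$-free.

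\medskip\noindent{\em Type} (a). Let $B$ be the smallest abelian subvariety of $A$ that contains $F_\sigma-F_\sigma$ for all $\sigma$. By countability, $F_\sigma$ generates $B$ for $\sigma$ very general. Set
$$b=\dim(B)\qquad\hbox{and}\qquad m=\max(b,2).$$

Let $L_i$ be of type (a). To show that a general point of $P_m$ is $L_i$-free, it is enough to find one such point. When $b\ge2$, Lemma~\ref{theta} below provides it.

When $b=1$, a general $F_\sigma$ is a translate of the elliptic curve $B$, and $\partial_\sigma$ is not tangent to it by Lemma~\ref{count}(ii). Suppose that no pair of points of $F_\sigma$ is $L_i$-free. The projective lines defined by the $\ell_x$, for $x\in F_\sigma$, then meet pairwise, so they have a common point or lie in a plane. In the second case, the plane contains $F_\sigma$. It is then spanned, for each $x\in F_\sigma$, by $\ell_x$ and the tangent line to $F_\sigma$ at $x$. In both cases, some nonzero vector lies in $\hT_x$ for all $x\in F_\sigma$, and this contradicts Lemma~\ref{tan}.

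It remains to bound $\dim(P_m)$. Consider the morphism
$$\pi:\P(\Omega_{H_1})\longrightarrow\P^{n-1}\times A/B$$
and let $b'$ be the dimension of a general fiber of $P_1\to\pi(P_1)$. Each $F_\sigma$ lies in a coset of $B$, hence $1\le b'\le b$ and $d_2\le b'$. We claim that
\begin{equation}\label{claim}
\dim(P_1)+b'\le 2n+b-5.
\end{equation}
\begin{itemize}
\item If $b'\le b-2$, this follows from (\ref{up}).
\item If $b'=b-1$, then $b\ge2$. Since $H_1$ is ample, the two successive equations of $(H_1)_\partial$ have a common zero on every coset of $B$, so $\pi$ is surjective. Its general fibers have dimension $b-2$. Hence $P_1\ne\P(\Omega_{H_1})$ and $\dim(P_1)\le2n-4$.
\item If $b'=b$, every point $([\partial],x)$ of $P_1$ satisfies $x+B\subset(H_1)_\partial$. Since $H_1$ is not stable under $B$, the points $x$ with $x+B\subset H_1$ form a set of dimension at most $n-2$. Fix such a point and let $s_1$ be an equation of $H_1$. Since $H_1$ is smooth, the sections $\partial s_1$, for $\partial\in T$, generate the ample line bundle $\cO_{x+B}(H_1)$. They therefore span a space of dimension at least $2$. The $[\partial]$ that are tangent to $H_1$ along $x+B$ thus form a linear space of dimension at most $n-3$, and $\dim(P_1)\le2n-5$.
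\end{itemize}
This proves (\ref{claim}). Together with (\ref{up}) and $m\ge b$, it gives
$$\dim(P_m)\le 2n+b-5+(m-2)(n-2)=m(n-1)+b-m-1<m(n-1),$$
and the theorem follows.
\end{proof}

We still have to prove the lemma used for type (a). It relies on the products of translates of a theta function that appear in the classical proof of Lefschetz's theorem (\cite{bl}, \S4.5).

\begin{lemm}\label{theta}
Let $M$ be an ample line bundle on $A$, let $e\ge3$, and let $\partial\in T$ be nonzero. Let $F\subset A$ be an irreducible subvariety that generates an abelian subvariety $B$ of dimension $b\ge1$. There exist $x_1,\dots,x_b\in F$ such that $([\partial],x_1,\dots,x_b)$ is $M^e$-free.
\end{lemm}

\begin{proof}
The difference of two very general points of $F$ lies in no proper abelian subvariety of $B$. An irreducible curve $C\subset F$ through these two points therefore generates $B$. Let $j$ be the largest integer such that some $j$-tuple of points of $C$ is $M^e$-free. We assume $j<b$ and look for a contradiction.

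View $T$ as the universal cover of $A$. Let $\theta$ be a canonical theta function for $M$, not identically zero, with divisor $D$ on $A$. For each $u\in T$,
$$s_u(z)=\theta(z+u)^{e-1}\,\theta(z-(e-1)u)$$
is a section of $M^e$ that vanishes to order at least $2$ along $D-u$.

Let $\widetilde C$ be the normalization of $C$. On a suitable small open subset $U$ of $T$, the pull-back of $D-u$ to $\widetilde C$ can be written as $\sum_l r_lx_l(u)$, where the $r_l$ are constant and the $x_l:U\to\widetilde C$ are holomorphic. The class of this divisor is given, up to translation, by the composition
$$T\longrightarrow A\stackrel{\phi_M}{\longrightarrow}\Pic^0(A)\longrightarrow\Pic^0(B)\longrightarrow\Pic^0(\widetilde C).$$
This composition has rank $b$: the first three maps are surjective and the last one has finite kernel, because $C$ generates $B$. Hence $b$ of the functions $x_l$, say $x_1,\dots,x_b$, have independent differentials.

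Fix $x\in C$ and a lift $z\in T$ of $x$. After shrinking $U$, we may assume that
\begin{itemize}
\item $x_1,\dots,x_b$ take their values in the smooth locus of $C$ and are part of a system of coordinates in which $U$ is a polydisc;
\item for all $u\in U$, any $j$ of the points $x_1(u),\dots,x_b(u)$ form a free tuple;
\item $s_u(z)\ne0$ for all $u\in U$.
\end{itemize}
Set $\zeta=\partial\theta/\theta$ and consider the meromorphic function on $T$ given by
$$g(u)=\frac{\partial s_u(z)}{s_u(z)}=(e-1)\,\zeta(z+u)+\zeta(z-(e-1)u).$$

Let $I\subset\{1,\dots,b\}$ have $j$ elements and let $u\in U$. The section $s_u$ annihilates $\sum_{l\in I}\ell_{x_l(u)}$. By maximality of $j$, this space contains a nonzero vector $\lambda\,\partial\hat x+\mu\,\hat x$ of $\ell_x$. Thus $\lambda g(u)+\mu=0$, so that $\lambda\ne0$ and $g(u)=-\mu/\lambda$. It follows that $g$ depends, on $U$, only on the coordinates $x_l$ with $l\in I$. Since $j<b$, no index belongs to all the sets $I$. Hence $g$ is constant on $U$, and therefore on $T$.

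Let $D'$ be the reduced union of those components of $D$ to which $\partial$ is not everywhere tangent. It is nonempty, since the ample divisor $D$ has finite stabilizer, and its inverse image in $T$ is the polar set of $\zeta$. As $g$ is constant, its two terms have the same polar set:
$$D'-x=[1-e]^{-1}(D'-x),$$
where $[1-e]$ denotes multiplication by $1-e$ on $A$. This map is \'etale, so $D'$ is numerically equivalent to $(e-1)^2D'$. This is impossible for $e\ge3$.
\end{proof}

\begin{rema}\label{sharp}\upshape
One cannot allow $e=2$ in type (a). Let $E$ be an elliptic curve, let $A=E^n$, and let $M$ be the exterior product of $n$ copies of $\cO_E(0)$. The members of the base-point-free system $|M^2|$ are pulled back from $(E/{\pm1})^n$. Let $X$ be the intersection of $c$ general members and let $\partial$ be tangent to the first factor. Then $X_\partial$ contains $X\cap(E[2]\times E^{n-1})$, which has dimension $n-c-1$. For $2\le c\le n-2$, this exceeds $\max(n-2c,0)$. In particular, $\Omega_X$ is not ample for any $c\le n-2$.
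\end{rema}

\subsection{The very ample case}

For arbitrary very ample line bundles, the same method loses at most one in the degree of ampleness, and it loses nothing when $c>n/2$.

\begin{theo}\label{va}
Let $L_1,\dots,L_c$ be very ample line bundles on an abelian variety $A$ of dimension $n$. For general $H_1\in|L_1|,\dots,H_c\in|L_c|$, the cotangent bundle of $H_1\cap\dots\cap H_c$ is $\max(n-2c+1,0)$-ample. In particular, it is ample when $c>n/2$.
\end{theo}

\begin{proof}
Assume the contrary, and apply \S\ref{ss12} with $X_0=A$ and $k=\max(n-2c+1,0)$. Let $m\ge1$ be the largest integer such that a general point of $P_m$ is free for all the $L_i$. Since $p+2c\ge n+2$, Lemma~\ref{count} gives
\begin{equation}\label{low2}
\dim(P_m)\ge m(n+2).
\end{equation}
For one of the $L_i$, which we call $L$, no point of $P_{m+1}$ is free. We work with the embedding defined by $L$.

Take $\sigma$ general and $x_1,\dots,x_{m-1},x$ general in $F_\sigma$. Write $\partial=\partial_\sigma$ and $\Lambda=\ell_{x_1}\oplus\dots\oplus\ell_{x_{m-1}}$, so that $\Lambda+\ell_x$ has dimension $2m$. By Lemma~\ref{count}(ii), there is a holomorphic arc $y(t)$ in $F_\sigma$ with $y(0)=x$ whose velocity $\partial'$ at $0$ is not in $\C\partial$. For $t\ne0$, the space $\Lambda+\ell_x+\ell_{y(t)}$ has dimension at most $2m+1$. The vectors
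$$\frac{\hat y(t)-\hat x}{t}\qquad\hbox{and}\qquad\frac{(\partial\hat y)(t)-\partial\hat x}{t}$$
are therefore dependent modulo $\Lambda+\ell_x$. Letting $t$ tend to $0$, we obtain
\begin{equation}\label{rel}
\lambda\,\partial'\partial\hat x+\mu\,\partial'\hat x\in\Lambda+\ell_x
\quad\hbox{for some }\partial'\notin\C\partial\hbox{ and }(\lambda,\mu)\ne(0,0).
\end{equation}
Thus (\ref{rel}) holds at every point $([\partial],x_1,\dots,x_{m-1},x)$ of a dense open subset of $P_m$.

Let $A'$ be the smallest abelian subvariety of $A$ whose tangent space contains all the $\partial_\sigma$, and let $a$ be its dimension. We have $\dim(P_0)\le a-1$. Fix a very general point $([\partial],x_1,\dots,x_{m-1})$ of $P_{m-1}$. By countability, $A'$ is also the smallest abelian subvariety whose tangent space contains $\partial$. The fiber of $P_m$ over this point has a component $Y\subset A$ of dimension $d_m$ whose general point satisfies (\ref{rel}), with a fixed space $\Lambda$ of dimension $2m-2$. Lemma~\ref{second} below gives $d_m\le 2m-1+n-a$. Using (\ref{dm}) for $d_1,\dots,d_{m-1}$, we get
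\begin{equation}\label{up2}
\dim(P_m)\le(a-1)+(m-1)n+(2m-1+n-a)=m(n+2)-2.
\end{equation}
This contradicts (\ref{low2}).
\end{proof}

The lemma that we used is a second-order version of Lemma~\ref{tan}. Its proof rests on the class $\partial\smile c_1(L)\in H^1(A,\cO_A)$, which is also central to the argument of \cite{deb}.

\begin{lemm}\label{second}
Let $L$ be very ample, let $\Lambda$ be a vector subspace of $V=H^0(A,L)^*$, and let $\partial\in T$ be nonzero. Let $a$ be the dimension of the smallest abelian subvariety of $A$ whose tangent space contains $\partial$. If $Y$ is an irreducible closed subvariety of $A$ whose general point $x$ satisfies {\rm(\ref{rel})}, then
$$\dim(Y)\le\dim(\Lambda)+1+n-a.$$
\end{lemm}

\begin{proof}
The $\ell_x$ are the fibers of a subbundle $\cE$ of $V\otimes\cO_A$, which fits into an exact sequence
\begin{equation}\label{ext}
0\to L^{-1}\to\cE\to L^{-1}\to0,
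\end{equation}
where the subbundle is spanned by $\hat x$. The dual of (\ref{ext}) is obtained from the sequence of $1$-jets of $L$ by contraction with $\partial$. Its class is therefore a nonzero multiple of $\partial\smile c_1(L)$. Let $R\to A$ be the bundle of lines in the fibers of $\cE$, and let $\Delta\subset R$ be the section $x\mapsto\C\hat x$.

We first prove the following statement.

\medskip\noindent$(*)$ {\em If $Z$ is an irreducible projective variety and $Z\to R$ is a morphism whose image misses $\Delta$, then the image of $Z$ in $A$ has dimension at most $n-a$.}

\medskip
We may assume that $Z$ is smooth. The tautological line splits the pull-back of (\ref{ext}) to $Z$, so $\partial\smile c_1(L)$ maps to $0$ in $H^1(Z,\cO_Z)$. Let $B$ be the abelian subvariety generated by the image of $Z$. The Albanese variety of $Z$ surjects onto $B$, hence $H^1(B,\cO_B)$ injects into $H^1(Z,\cO_Z)$, and $\partial\smile c_1(L)$ restricts to $0$ on $B$. Up to a nonzero scalar, cup product with $c_1(L)$ is the differential of $\phi_L:A\to\Pic^0(A)$. Thus $\partial$ is tangent to the kernel of the surjection $A\to\Pic^0(B)$ induced by $\phi_L$. This gives $a\le n-\dim(B)$ and proves $(*)$.

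Assume now $\dim(Y)\ge\dim(\Lambda)+2+n-a$. Cut $Y$ by $\dim(\Lambda)$ general hyperplanes and let $Y'$ be an irreducible component of the section. Its dimension is at least $2+n-a$, and its general point satisfies (\ref{rel}). By Lemma~\ref{tan}, we have
\begin{equation}\label{disj}
\hT_x\cap\Lambda=0\qquad\hbox{for {\em all} }x\in Y'.
\end{equation}

The second fundamental form $T\otimes\cE\to(V\otimes\cO_A)/\cE$ of $\cE$ sends $\partial'\otimes(\lambda\,\partial\hat x+\mu\,\hat x)$ to the class of $\lambda\,\partial'\partial\hat x+\mu\,\partial'\hat x$. By (\ref{disj}), the spaces $\Lambda+\ell_x$ form a vector bundle on $Y'$. The condition
$$\lambda\,\partial'\partial\hat x+\mu\,\partial'\hat x\in\Lambda+\ell_x$$
on the pair $([\lambda\,\partial\hat x+\mu\,\hat x],[\partial'])$ therefore defines a closed subset of $R\vert_{Y'}\times\P^{n-1}$. By hypothesis, this subset has an irreducible component $Z$ that dominates $Y'$ and on which $[\partial']$ is not identically equal to $[\partial]$.

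At a point of $Z$ that lies over $\Delta$, we have $\lambda=0$. By (\ref{disj}),
$$\partial'\hat x\in(\Lambda+\ell_x)\cap\hT_x=\ell_x,$$
so that $[\partial']=[\partial]$ at such a point.

Let $z$ be a general point of $Z$. Choose a hyperplane of $\P^{n-1}$ that contains the image of $z$ and does not contain $[\partial]$. Let $Z'$ be an irreducible component through $z$ of its inverse image in $Z$. By what we just saw, the image of $Z'$ in $R$ misses $\Delta$. On the other hand, $\dim(Z')\ge\dim(Z)-1$, and the fiber of $Z'\to Y'$ through $z$ has dimension at most $\dim(Z)-\dim(Y')$. The image of $Z'$ in $A$ thus has dimension at least $\dim(Y')-1>n-a$, which contradicts $(*)$.
\end{proof}

\begin{remas}\upshape
(1) The proofs of Theorem~\ref{va} and of Lemmas~\ref{tan}, \ref{count}, and \ref{second} apply without change to incomplete linear systems that embed $A$. Hence, {\em for any embedding of an abelian variety of dimension $n$ in a projective space, a general linear section of dimension less than $n/2$ has ample cotangent bundle.}

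(2) By Remark~\ref{sharp}, Theorem~\ref{va} is false for line bundles that are only ample and globally generated.
\end{remas}

\subsection{Cohomology of symmetric tensors}

If $\cE$ is a $k$-ample vector bundle and $\mathcal G$ a coherent sheaf on a projective variety $X$, then $H^q(X,\Sym^r\cE\otimes\mathcal G)=0$ for $q>k$ and $r\gg0$ (\cite{som}, Proposition (1.7)). The vanishing theorem obtained in \cite{deb} for large and divisible exponents therefore holds in small degrees.

\begin{coro}
Let $X=H_1\cap\dots\cap H_c$ be as in Theorem~\ref{main} and let $\mathcal G$ be a coherent sheaf on $X$. We have
$$H^q(X,\Sym^r\Omega_X\otimes\mathcal G)=0\qquad\hbox{for }q>\max(n-2c,0)\hbox{ and }r\gg0.$$
For $X$ as in Theorem~\ref{va}, the same holds for $q>\max(n-2c+1,0)$.
\end{coro}

\subsection{The remaining case}\label{ss24}

Theorems~\ref{main} and \ref{va} suggest the following statement, which we have not been able to prove in general.

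\begin{conj}
For any very ample line bundles $L_1,\dots,L_c$ on an abelian variety of dimension $n$, the intersection of general members of $|L_1|,\dots,|L_c|$ has a $\max(n-2c,0)$-ample cotangent bundle.
\end{conj}

Theorem~\ref{va} proves it for $c>n/2$, and Theorem~\ref{main} proves it when all the $L_i$, except possibly one, are of type (a) or (b). As far as ampleness itself is concerned, only the case $n=2c$ is left, and there Theorem~\ref{va} gives $1$-ampleness. The argument stops at this point because the lower bound (\ref{low2}) drops to $m(n+1)$, which is compatible with (\ref{up2}) as soon as $m\ge2$.

\end{document}
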